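\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\vre}{\varepsilon}
\newcommand{\ssm}{\smallsetminus}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\pr}{pr}

\begin{document}

\title[Escape on average and dimension drop]
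{Escape on average and dimension drop\\ in homogeneous spaces of finite volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be any lattice in a connected Lie group $G$, and let $O\subset G/\Gamma$ be open. For every ergodic one-parameter flow we show that the set of points escaping $O$ with frequency $\delta$ has less than full Hausdorff dimension exactly when $\delta$ exceeds the measure of $O^c$. For exponentially mixing flows we bound the codimension from below in terms of relative entropy, and show that on compact spaces this bound is optimal up to a constant. We also prove the Dimension Drop Conjecture for every subsemigroup of $G$ acting ergodically.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a connected Lie group of dimension $d\ge1$ and $\Gamma$ a lattice in $G$, not necessarily uniform. Put $X=G/\Gamma$, and let $\mu$ be the invariant probability measure on $X$. For a subsemigroup $F\subset G$ and an open set $O\subset X$ write
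$$E(F,O):=\{x\in X: Fx\cap O=\varnothing\}.$$
The `Dimension Drop Conjecture', which goes back to a question of Mirzakhani and is stated in \cite{KMi3}, predicts that if $E(F,O)$ is a null set, then its Hausdorff dimension is less than $d$. For diagonalizable flows it was established on compact spaces (see \cite{KMi1}), in rank one \cite{EKP}, on the space of lattices \cite{KMi2}, and on irreducible quotients of semisimple groups and certain products of them \cite{KMi3}.

Now let $F^+=(g_t)_{t\ge0}$ be a one-parameter subsemigroup, and denote time averages by
$$S_Rf(x):=\frac1R\int_0^Rf(g_tx)\,dt.$$
Following Kleinbock and Mirzadeh \cite{KMi4}, for $0<\delta\le1$ we consider the set
$$E_\delta(F^+,O):=\Big\{x\in X:\limsup_{R\to\infty}S_R1_{O^c}(x)\ge\delta\Big\}$$
of points that {\sl $\delta$-escape $O$ on average}. It contains the set $\widetilde E(F^+,O)$ of points whose trajectories stay out of $O$ from some time on. For an ergodic flow it is conull when $\delta\le\mu(O^c)$ and null otherwise. One would like to know whether the dimension drops for all $\delta>\mu(O^c)$, and by how much.

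\smallskip
We need some notation. The metric `$\dist$' on $G$ and on $X$ comes from a right-invariant Riemannian structure. Open balls are written $B(\rho)\subset G$ (centered at $e$) and $B(x,\rho)\subset X$, and
$$\sigma_rO:=\{x\in X:\dist(x,O^c)>r\}.$$
By $\dim$ we mean Hausdorff dimension, with $\dim\varnothing=0$, and $\codim E:=d-\dim E$. Constants implied by $\ll$, $\gg$, $\asymp$ depend only on $X$, its metric and the flow. We write $\mu(f)=\int f\,d\mu$, $\|f\|$ for the $L^2$ norm, and $\|f\|_k$ for the $L^2$ Sobolev norm of order $k$ defined by a basis of $\fg=\Lie(G)$. The space $C^\infty_2(X)$ consists of smooth functions for which all these norms are finite. The flow is {\sl exponentially mixing} if for some $\gamma>0$ and $\ell\in\N$
\begin{equation}\label{em}
\big|\mu\big((\varphi\circ g_t)\psi\big)-\mu(\varphi)\mu(\psi)\big|\ll e^{-\gamma t}\|\varphi\|_\ell\|\psi\|_\ell
\qquad\big(\varphi,\psi\in C^\infty_2(X),\ t\ge0\big).
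\end{equation}

Our starting point is the following result.

\begin{thm}[{\cite[Theorem 1.2]{KMi4}}]\label{old}
Suppose that $X$ is compact and that $F^+$ is $\Ad$-diagonalizable and exponentially mixing. Then for all small enough $r$, with $y=\mu(\sigma_rO)$,
$$\codim E_\delta(F^+,O)\gg\frac{y\,\phi(y,\sqrt{1-\delta})}{\log(1/r)},$$
where $\phi(y,s)=(1-s)\log\frac{(1-s)^2}{1-y/2}+s\log\frac{s}{1+y/4}$.
\end{thm}

This bound is positive only if $\delta>1-y^2/4$, and it never exceeds $y^2/\log(1/r)$. We replace $y\phi$ by the relative entropy
$$I(\delta,q):=\delta\log\frac\delta q+(1-\delta)\log\frac{1-\delta}{1-q},$$
with the conventions $0\log0=0$ and $I(\delta,0)=\infty$. We also remove both compactness and diagonalizability.

\begin{thm}\label{main}
Let $F^+$ be exponentially mixing on $X$. Let $O\subset X$ be open, $0<r\le1/2$ and $q:=1-\mu(\sigma_rO)$. Then for every $q<\delta\le1$
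\begin{equation}\label{mainbound}
\codim E_\delta(F^+,O)\gg\min\left\{\delta,\ \frac{I(\delta,q)}{\log(1/r)}\right\}.
\end{equation}
\end{thm}

One has $I(\delta,q)\ge(\delta-q)^2/\big(2\min(\delta,1-q)\big)$. So wherever Theorem \ref{old} is non-trivial, \eqref{mainbound} gives $\codim\gg y/\log(1/r)$, a gain of at least a factor $1/y$. At $\delta=1$ it also improves the bound $y/\log(1/ry)$ obtained in \cite{KMi1} for eventual escape. Up to the constant, no better bound in terms of $\delta$, $q$ and $r$ is possible:

\begin{thm}\label{sharp}
Let $X$ be compact and $F^+$ exponentially mixing. For any $0<q<\delta\le1$ there are arbitrarily small $r>0$ and open sets $O$ with $\mu(\sigma_rO)\ge1-q$ and
$$\codim E_\delta(F^+,O)\ll\frac{I(\delta,q)}{\log(1/r)}.$$
The implied constant does not depend on $q$, $\delta$, $r$.
\end{thm}

For a ball of radius $\rho$ the lower bound in \cite{KMi1} is $\rho^d/\log(1/\rho)$; see also \cite{Ka}. Applying Theorem \ref{main} to a tube around an orbit segment yields the true order of magnitude.

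\begin{cor}\label{balls}
Let $X$ be compact and $F^+$ exponentially mixing. For all $z\in X$ and all small $\rho$,
$$\codim\widetilde E\big(F^+,B(z,\rho)\big)\asymp\codim E_1\big(F^+,B(z,\rho)\big)\asymp\rho^{d-1}.$$
\end{cor}

The qualitative statement needs no mixing at all.

\begin{thm}\label{allflows}
Let $F^+$ be an arbitrary one-parameter subsemigroup of $G$. For every $\varphi\in C_c(X)$ there is a continuous function $\varphi^*$ on $X$ such that
$$\dim\Big\{x\in X:\limsup_{R\to\infty}|S_R\varphi(x)-\varphi^*(x)|>\xi\Big\}<d\quad\text{for every }\xi>0.$$
In particular, if the flow is ergodic and $O$ is open, then
$$\dim E_\delta(F^+,O)<d\iff\delta>\mu(O^c).$$
\end{thm}

\begin{thm}\label{ddc}
Let $F$ be any subsemigroup of $G$ acting ergodically on $X$. Then $\dim E(F,O)<d$ for every non-empty open $O\subset X$.
\end{thm}

Ergodicity cannot simply be dropped from Theorem \ref{ddc}, so the conjecture has to be read with this hypothesis. Indeed, let $X=X_1\times\R/\Z$ with $F$ acting trivially on the circle, and let $K\subset\R/\Z$ be a compact null set of dimension one. For $O=X_1\times K^c$ the set $E(F,O)=X_1\times K$ is null and has full dimension.

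\smallskip
The closest recent work is that of Kim and Mor \cite{KiM}. They prove a sub-Gaussian large deviation estimate for compactly supported smooth functions, for exponentially mixing $\R$-diagonalizable translations on finite volume quotients of semisimple groups. By a covering argument such as Lemma \ref{dimlem} below, an estimate of that kind gives a dimension drop for all $\delta>\mu(O^c)$ in their setting, so we do not claim that case of Theorem \ref{allflows} as new. Large deviations at a non-Archimedean place were studied earlier by Khayutin \cite{Kh}. For escape to infinity see \cite{GS,RHW}, and for the Teichm\"uller flow see \cite{MRC}. We estimate subsets of $X$ only; the slices along subgroups considered in \cite[Theorem 1.5]{KMi4} are not treated here.

Theorem \ref{main} is deduced from the following inequality, an analogue of the Chernoff bound for walks on expander graphs \cite{Gi}. Its error term is proportional to a variance and involves no injectivity radius, which is why no height function is needed.

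\begin{thm}\label{product}
Let $F^+$ be exponentially mixing. There are $c>0$ and $T_0\ge1$ with the following property. Let $T\ge T_0$ and $\vre=e^{-cT}$, and let $v,w:X\to[0,1/\vre]$ be Borel functions such that $\mu(w)=1$ and $v(x)\le w(x')$ whenever $\dist(x,x')<\vre$. Then for all $N\in\N$
$$\int_X\prod_{n=1}^Nv(g_{nT}x)\,d\mu(x)\le\big(1+\vre\|w-1\|^2\big)^N.$$
\end{thm}

Section \ref{reduction} derives Theorem \ref{main} from Theorem \ref{product}. After the preliminaries of \S\ref{aux}, the latter is proved in \S\ref{translates}. Theorems \ref{allflows} and \ref{ddc} are proved in \S\ref{flows} and \S\ref{semigroups}, and \S\ref{optimal} contains the proofs of Theorem \ref{sharp} and Corollary \ref{balls}.

\section{Theorem \ref{product} $\Rightarrow$ Theorem \ref{main}}\label{reduction}

Write $g_t=\exp(tZ)$ for $t\in\R$ and put $\Lambda:=1+\|\ad Z\|$, so that $g_t$ is $e^{\Lambda|t|}$-Lipschitz on $X$. The next lemma holds for every flow.

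\begin{lem}\label{dimlem}
Let $f:X\to\R$ be bounded and uniformly continuous, and suppose that for some $T>0$ and $b\in\R$
\begin{equation}\label{moment}
\int_X\exp\Big(\sum_{n=1}^Nf(g_{nT}x)\Big)d\mu(x)\le e^{bN}\quad\text{for all }N\in\N.
\end{equation}
Then for every $b'>b$
$$\codim\Big\{x:\limsup_{R\to\infty}S_Rf(x)\ge b'\Big\}\ge\min\Big\{d,\frac{b'-b}{\Lambda T}\Big\}.$$
\end{lem}

\begin{proof}
We have $NS_{NT}f(x)=\frac1T\int_{-T}^0\sum_{n=1}^Nf(g_{nT}g_sx)\,ds$. Hence $\mu\big(e^{NS_{NT}f}\big)\le e^{bN}$ by Jensen's inequality and the invariance of $\mu$.

Fix a compact set $K$ and $\xi>0$. Choose $\rho>0$ so that $f$ varies by less than $\xi$ between points at distance less than $\rho$, and put
$$\rho_N:=\rho e^{-\Lambda NT},\qquad K_N:=\{x\in K:S_{NT}f(x)>b'-\xi\}.$$
On the $\rho_N$-neighborhood of $K_N$ we have $S_{NT}f>b'-2\xi$, so this neighborhood has measure at most $e^{-(b'-b-2\xi)N}$. Taking a maximal $2\rho_N$-separated subset, we cover $K_N$ by $O_K\big(\rho_N^{-d}e^{-(b'-b-2\xi)N}\big)$ balls of radius $2\rho_N$. Thus $\limsup K_N$ has zero $s$-dimensional Hausdorff measure for every positive $s>d-\frac{b'-b-2\xi}{\Lambda T}$. Since $f$ is bounded, $\limsup K_N$ contains all points of $K$ with $\limsup_RS_Rf\ge b'$. Now let $\xi\to0$ and exhaust $X$ by compact sets.
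\end{proof}

\begin{proof}[Proof of Theorem \ref{main} assuming Theorem \ref{product}]
We may assume $O\ne X$, and also $\delta<1$, since the case $\delta=1$ follows by letting $\delta\uparrow1$. Put $q':=\max(q,r\delta)<\delta$ and $I':=I(\delta,q')$. Choose a Borel set $O'\subset\sigma_rO$ of measure $1-q'$, and let
$$w:=\frac{1-\delta}{1-q'}\ \text{ on }O',\qquad w:=\frac{\delta}{q'}\ \text{ on }X\ssm O'.$$
Then $\mu(w)=1$ and $w\le1/r$. As $(y\log y)''\ge r$ on $(0,1/r]$, Taylor's formula gives
\begin{equation}\label{var}
I'=\mu(w\log w-w+1)\ge\tfrac r2\|w-1\|^2.
\end{equation}
Take $T:=\max\big(T_0,c^{-1}\log(4/r)\big)\ll\log(1/r)$, so that $\vre\le r/4$. Define
$$\chi(x):=\max\Big(0,1-\frac{2\dist(x,O^c)}r\Big),\qquad
f:=\chi\log\frac\delta{q'}+(1-\chi)\log\frac{1-\delta}{1-q'}.$$
If $\chi(x)=0$, then $e^{f(x)}=\min w$. If $\chi(x)>0$, then $B(x,\vre)$ misses $O'$, so $w=\delta/q'\ge e^{f(x)}$ on this ball. Hence Theorem \ref{product} applies to $v=e^f$, and by \eqref{var} it yields \eqref{moment} with $b=I'/2$.

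For $x\in E_\delta(F^+,O)$ we have $\limsup S_R\chi(x)\ge\delta$, and so $\limsup S_Rf(x)\ge I'$. By Lemma \ref{dimlem},
$$\codim E_\delta(F^+,O)\ge\min\Big\{d,\frac{I'}{2\Lambda T}\Big\}.$$
If $q'=q$, we are done. Otherwise $q'=r\delta$, and the inequality $a\log(a/a')\ge a-a'$ gives
$I'\ge\delta\big(\log\frac1r-1+r\big)\gg\delta\log\frac1r$.
\end{proof}

\section{Auxiliary facts}\label{aux}

\subsection{Thin sets}
Call a subset of a homogeneous space {\sl thin} if it is empty or has less than full Hausdorff dimension. A finite union of thin sets is thin. An equivariant map of homogeneous spaces is locally a projection, and $\dim(E\times\R^k)=\dim E+k$ for $E\neq\varnothing$. So a set is thin if and only if its preimage under such a map is thin.

\subsection{Smoothing and local maxima}
The group $G$ is unimodular. For a smooth kernel $\theta$ supported in $B(1)$ put $\Theta f(x):=\int_Gf(gx)\theta(g)\,dg$. Derivatives of $\Theta f$ fall on the kernel, so
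\begin{equation}\label{smooth}
\|\Theta f\|_k\ll_k\|\theta\|_{C^k}\|f\|.
\end{equation}
The adjoint of $\Theta$ has the same form, with kernel $\theta(g^{-1})$. For $0<\rho\le1$ we denote by $\Theta_\rho$ such an operator whose kernel is a probability density supported in $B(\rho)$, with $C^k$ norms $O_k(\rho^{-d-k})$.

Let $\cM_\rho f(x):=\sup_{g\in B(\rho)}|f(gx)|$; this function is lower semicontinuous. Apply the Sobolev inequality on a ball in $G$ to $g\mapsto f(gx)$ and integrate over $x$. This gives, for smooth $f$,
\begin{equation}\label{sob}
\|\cM_\rho f\|\ll\|f\|_d\qquad(\rho\le2).
\end{equation}

\subsection{A random walk along unstable leaves}\label{walk}
Decompose $\fg=\fh\oplus\fh^0\oplus\fh^-$ into the sums of generalized eigenspaces of $\ad Z$ whose eigenvalues have positive, zero and negative real part. Let $H$ and $H^-$ be the connected (nilpotent) subgroups corresponding to $\fh$ and $\fh^-$, and put $\tilde\fh:=\fh^0\oplus\fh^-$. There is $\lambda>0$ such that for $t\ge0$
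\begin{equation}\label{growth}
\|\Ad g_{-t}|_\fh\|\ll e^{-\lambda t},\qquad\|\Ad g_t|_{\tilde\fh}\|\ll(1+t)^d.
\end{equation}

Let $T\ge1$ and let $\eta>0$ be small. Rescale a fixed smooth probability density supported in the unit ball of $\fh$ by the factor $\eta$, and let $\omega$ be its image in $H$ under $\exp$. (If $\fh=0$, it is a point mass.) In total variation,
\begin{equation}\label{folner}
\|u\omega-\omega\|_{TV}\ll\dist_H(u,e)/\eta\qquad(u\in H).
\end{equation}
Let $h_1,h_2,\dots$ be independent with law $\omega$, and let $x_n:=g_Th_nx_{n-1}$. This Markov chain has transition operator
$$Qf(x):=\int_Hf(g_Thx)\,d\omega(h),$$
which preserves $\mu$. We have $x_n=g_{nT}p_nx_0$, where
$$p_n:=k_n\cdots k_1,\qquad k_i:=g_{-(i-1)T}h_ig_{(i-1)T}.$$
By \eqref{growth} the $p_n$ converge to some $p_\infty\in H$, and
\begin{equation}\label{shadow}
\begin{aligned}
\dist_H(p_n,p_\infty)&\ll\eta e^{-\lambda nT},\\
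\dist(g_tp_\infty x_0,g_tp_nx_0)&\ll\eta\quad\text{for all }t\le nT+2.
\end{aligned}
\end{equation}
Thus the chain stays within $O(\eta)$ of the true orbit of $p_\infty x_0$. If $x_0$ has law $\mu$ and is independent of the $h_i$, then $p_\infty x_0$ has law $\mu$ as well. Finally, the law of $p_n$ is an average of left translates of $\omega$. It is supported within $O(\eta)$ of $e$, and its density has $C^k$ norm $O_k(\eta^{-d-k})$, uniformly in $n$.

\section{Equidistribution of translates and the proof of Theorem \ref{product}}\label{translates}

In this section we assume \eqref{em}. Put
$$m:=\ell+d+1,\qquad c_1:=\min\Big(\frac\lambda2,\frac{\gamma}{6(2d+\ell)}\Big),$$
and run the walk with $\eta=e^{-c_1T}$. The next lemma uses Margulis' thickening argument, as in \cite{KM1,KMi1}. The difference is that the error is measured through local maxima in $L^2$, instead of pointwise.

\begin{lem}\label{equi}
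If $T$ is large enough, then for all $j\in\N$ and $f\in C^\infty_2(X)$
$$\big\|\cM_1\big(Q^jf-\mu(f)\big)\big\|\le e^{-c_1jT}\|f\|_m.$$
\end{lem}

\begin{proof}
Put $t:=jT$ and $\zeta:=e^{-2c_1t}$. Let $v\in\tilde\fh$ be independent of $p_j$, with a smooth density at scale $\zeta$. Near the identity, $(v,h)\mapsto\exp(v)h$ is a diffeomorphism from $\tilde\fh\times H$ to $G$. Hence $\exp(v)p_j$ has a smooth density $\theta$ supported in $B(1)$, and
$$\|\theta\|_{C^{d+\ell}}\ll(\eta\zeta)^{-2d-\ell}\le e^{\gamma t/2}.$$
Let $\Theta$ be the corresponding operator, and put $\tilde Q\psi:=\Theta(\psi\circ g_t)$.

Let $\psi\in C_2^\infty(X)$ have mean zero, let $\partial$ be a monomial of degree at most $d$ in the basis of $\fg$, and let $\varphi\in L^2(X)$. By \eqref{em} and \eqref{smooth},
$$|\langle\partial\tilde Q\psi,\varphi\rangle|=|\langle\psi\circ g_t,(\partial\Theta)^*\varphi\rangle|
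\ll e^{-\gamma t}\|\psi\|_\ell\|\theta\|_{C^{d+\ell}}\|\varphi\|.$$
Together with \eqref{sob} this shows that for every $\psi\in C^\infty_2(X)$
\begin{equation}\label{thick}
\big\|\cM_1\big(\tilde Q\psi-\mu(\psi)\big)\big\|\ll e^{-\gamma t/2}\|\psi\|_\ell.
\end{equation}

Now $Q^jf(x)$ and $\tilde Qf(x)$ are the expectations of $f(g_tp_jx)$ and $f(g_t\exp(v)p_jx)$. By \eqref{growth} these two points are at distance $O(t^d\zeta)$, which is less than $1$. Put $\psi:=\Theta_1\cM_2|\nabla f|$, so that $\psi\ge\cM_1|\nabla f|$. Then pointwise
$$|Q^jf-\tilde Qf|\ll t^d\zeta\,\tilde Q\psi.$$
By \eqref{thick}, \eqref{smooth} and \eqref{sob}, $\|\cM_1\tilde Q\psi\|\ll\|\psi\|_\ell\ll\|f\|_{d+1}$. Applying \eqref{thick} to $f$ as well, we bound the norm in the lemma by $O(e^{-\gamma t/2}+t^de^{-2c_1t})\|f\|_m$. For large $T$ this is at most $e^{-c_1t}\|f\|_m$.
\end{proof}

Note that the lemma forces $\fh\ne0$, since otherwise $Q$ would be an isometry of $L^2(X)$.

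\begin{proof}[Proof of Theorem \ref{product}]
Take $c:=c_1/(d+m+2)$ and $T_0$ large, and write $\Theta:=\Theta_{\vre/2}$. We have $v(x')\le\Theta w(x)$ whenever $\dist(x,x')<\vre/2$. By \eqref{shadow} it follows that $v(g_{nT}p_\infty x_0)\le\Theta w(x_n)$ for all $n$. Choosing $x_0$ with law $\mu$, we see that the integral to be estimated is at most $\mu(\Psi_N)$, where
$$\Psi_0:=1,\qquad\Psi_{n+1}:=Q(\Theta w\cdot\Psi_n).$$

We construct majorants of the $\Psi_n$. Put $b:=w-1$, so that $\mu(b)=0$ and $|b|\le1/\vre$. For $n\ge0$ define recursively
\begin{align*}
\Phi_n&:=1+\sum_{0\le k<n}Q^{n-k}f_k,&\alpha_n&:=\mu(\Phi_n),\\
u_n&:=\cM_1(\Phi_n-\alpha_n),&f_n&:=\Theta(\alpha_nb+|b|u_n).
\end{align*}
All these functions are bounded, and $f_n\in C^\infty_2(X)$. Since $u_n(gx)\ge|\Phi_n(x)-\alpha_n|$ for $g\in B(1)$,
$$f_n\ge\alpha_n\Theta b+\Theta|b|\cdot|\Phi_n-\alpha_n|\ge\Theta b\cdot\Phi_n.$$
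Therefore $\Phi_{n+1}=Q(\Phi_n+f_n)\ge Q(\Theta w\cdot\Phi_n)$, and $\Phi_n\ge\Psi_n$ by induction. Also
\begin{equation}\label{alpha}
\alpha_{n+1}=\alpha_n+\mu(|b|u_n),
\end{equation}
so the sequence $\alpha_n$ is non-decreasing.

We claim that $\|u_n\|\le\vre\alpha_n\|b\|$. This is clear for $n=0$. If it holds for all $k<n$, then \eqref{smooth} gives, for these $k$,
$$\|f_k\|_m\ll\vre^{-d-m}\big(\alpha_k\|b\|+\vre^{-1}\|u_k\|\big)\le2\vre^{-d-m}\alpha_n\|b\|.$$
Since $\Phi_n-\alpha_n=\sum_{k<n}\big(Q^{n-k}f_k-\mu(f_k)\big)$, Lemma \ref{equi} yields
$$\|u_n\|\ll e^{-c_1T}\vre^{-d-m}\alpha_n\|b\|=\vre^2\alpha_n\|b\|.$$
The implied constant is independent of $n$, so the claim follows once $T_0$ is large. By \eqref{alpha} and Cauchy--Schwarz, $\alpha_{n+1}\le(1+\vre\|b\|^2)\alpha_n$. Hence
$\mu(\Psi_N)\le\alpha_N\le(1+\vre\|b\|^2)^N$.
\end{proof}

\section{Proof of Theorem \ref{allflows}}\label{flows}

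The flow is now arbitrary. We prove three preliminary statements and then combine them by compactness.

\subsection{Horospherical invariance}
That limits of empirical measures along a typical orbit are horospherically invariant is an idea of Chaika and Eskin \cite{CE}; see also \cite{Sh,MRC}. We use in addition that \eqref{moment} is symmetric under time reversal, which gives invariance under $H$ and $H^-$ together.

\begin{lem}\label{cob}
Let $\varphi\in C_c(X)$, $u\in H\cup H^-$ and $f:=\varphi\circ u-\varphi$. For every $\xi>0$ the set $\{x:\limsup_R|S_Rf(x)|\ge4\xi\}$ is thin.
\end{lem}

\begin{proof}
We may assume $|f|\le1$ and $\xi<1$. Let $u\in H$. By \eqref{shadow} and uniform continuity we can fix $\eta$ so that $|f(g_{nT}p_\infty x_0)-f(x_n)|\le\xi$ for all $T\ge1$ and all $n$. Since $ug_Th=g_T(g_{-T}ug_T)h$, by \eqref{folner} we can then fix $T$ so that $|Qf|\le\xi$ everywhere. From $e^y\le1+y+y^2$ for $|y|\le1$ we get $Q(e^{\pm\xi f})\le e^{2\xi^2}$. By the Markov property, \eqref{moment} holds for $\pm\xi f$ with $b=3\xi^2$.

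If $u\in H^-$, the same argument for the reversed flow gives \eqref{moment} with $g_{-nT}$ in place of $g_{nT}$. The substitution $x\mapsto g_{(N+1)T}x$ turns this into \eqref{moment} itself. In both cases Lemma \ref{dimlem} finishes the proof.
\end{proof}

\subsection{Quasiunipotent flows}
The flow is {\sl quasiunipotent} if all eigenvalues of $\ad Z$ are purely imaginary. We use the following form of Ratner's theorems (\cite[Theorem B]{R2} and \cite[Theorem 1.1]{R1}). Let $\Delta$ be a lattice in a Lie group and $(v_t)$ an $\Ad$-unipotent one-parameter subgroup. Then $(v_t\Delta)_{t\ge0}$ equidistributes to the $L$-invariant probability measure $m_L$ on a closed orbit $L\Delta$, where $L$ is a closed connected subgroup containing $(v_t)$. For fixed $\Delta$, only countably many $L$ arise in this way. The reduction to the unipotent case below is a standard device; cf.\ \cite{St}.

\begin{prop}\label{qu}
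Let $G$ be any connected Lie group and $D$ a closed subgroup such that $Y=G/D$ has a finite invariant measure. Let $(g_t)$ be quasiunipotent. For every $\psi\in C_c(Y)$ there is a continuous function $\psi^*$ on $Y$ such that $S_R\psi\to\psi^*$ outside a thin set.
\end{prop}

\begin{proof}
We may take $G$ simply connected. Let $Z_s$ be the semisimple part of $\ad Z$; it is a derivation annihilating $Z$. The closure $C$ of $\{c_t:=e^{tZ_s}\}$ in $\Aut(\fg)=\Aut(G)$ is a torus fixing every $g_t$. In $\hat G:=C\ltimes G$ the one-parameter subgroup $u_t:=c_{-t}g_t$ is $\Ad$-unipotent. The map $\pr:\hat G/D\to Y$, $cgD\mapsto gD$, satisfies $\pr\circ u_t=g_t\circ\pr$. Recall from \cite[Lemma 1.6]{Rag} that for closed subgroups $D\subset M\subset\hat G$, the space $\hat G/D$ has a finite invariant measure if and only if both $\hat G/M$ and $M/D$ do. In particular $\hat G/D$ has one.

Let $\mathfrak d=\Lie(D)$, and consider the equivariant map $\hat gD\mapsto\Ad\hat g(\mathfrak d)$ to a Grassmannian. There every $u_t$-orbit converges as $t\to\infty$, so recurrent points are fixed. By Poincar\'e recurrence and continuity, every $\Ad\hat g(\mathfrak d)$ is fixed by $u_t$. Hence for all $g\in G$ the group $g^{-1}u_tg$ lies in the normalizer $M$ of $D^\circ$ in $\hat G$. Let $v^g_t$ be its image in $M/D^\circ$. The group $\Delta:=D/D^\circ$ is a lattice in $M/D^\circ$, so Ratner's theorem attaches a subgroup $L_g$ to $(v_t^g)$.

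For each $L$ that occurs, the set $\Sigma_L:=\{g\in G:(v^g_t)\subset L\}$ is the zero set of a real analytic map, being defined by a linear condition on $\Ad g^{-1}$. Let $\Sigma$ be the union of those $\Sigma_L$ which differ from $G$. This is a countable union, so $\dim\Sigma\le\dim G-1$, unless $\Sigma$ is empty. If $g\notin\Sigma$, then $\Sigma_{L_g}=G$, and therefore $L_{g'}\Delta\subset L_g\Delta$ for all $g'$. By symmetry, $L_g$ is one and the same group $L$ for all $g\notin\Sigma$.

Regard $m_L$ as a measure on $M/D\subset\hat G/D$. Since $g_tgD=\pr(g\cdot g^{-1}u_tgD)$, for $g\notin\Sigma$ we obtain
$$S_R\psi(gD)\to\int\psi\big(\pr(gy)\big)\,dm_L(y).$$
The right hand side is a continuous function of $g\in G$. For each $k\in D$ it takes equal values at $g$ and $gk$ when $g$ lies in the dense set $G\ssm(\Sigma\cup\Sigma k^{-1})$. So it descends to a continuous function $\psi^*$ on $Y$.
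\end{proof}

\subsection{Non-escape of mass}

\begin{lem}\label{tight}
Let $K_0\subset X$ be compact, and let $\Omega$ be the closure of $\bigcup_{t\in\R}g_tK_0$. For every $\xi>0$ there is a compact set $K\subset X$ such that
$\{x\in\Omega:\limsup_RS_R1_{K^c}(x)\ge\xi\}$ is thin.
\end{lem}

\begin{proof}
We pass to irreducible factors as in \cite[\S2]{GS}. Let $G'$ be the largest center-free semisimple quotient of $G$ without compact factors. The image $\Gamma'$ of $\Gamma$ is a lattice in $G'$, and the map $X\to G'/\Gamma'$ is proper \cite[Lemma 6.1]{BQ}. Split $\Gamma'$, up to finite index, into irreducible lattices \cite[Theorem 5.22]{Rag} and discard the uniform ones. This gives a proper equivariant map $X\to\prod_{i=1}^kX_i$, where $X_i=G_i/\Gamma_i$, the group $G_i$ is center-free semisimple without compact factors, and $\Gamma_i$ is irreducible and non-uniform. It suffices to prove the statement in each $X_i$ with $\xi/k$ in place of $\xi$. There are three cases.

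If $(g_t)$ is bounded in $G_i$, the image of $\Omega$ in $X_i$ is relatively compact.

If $(g_t)$ is unbounded and quasiunipotent in $G_i$, it is ergodic on $X_i$ by Moore's theorem \cite{Mo1}. Apply Proposition \ref{qu} to a function $\psi\in C_c(X_i)$ with $0\le\psi\le1$ and integral greater than $1-\xi/k$. By ergodicity $\psi^*$ equals this integral, so $\supp\psi$ is the required compact set.

Otherwise $\dist(g_t,e)\gg t$ in $G_i$. By \cite[Theorem 1.12 and Corollary 3.5]{KM2}, correlations of functions in $C_2^\infty(X_i)$ under $g\in G_i$ decay exponentially in $\dist(g,e)$, so \eqref{em} holds on $X_i$. Apply Theorem \ref{main} with $r=1/2$, $\delta=\xi/k$ and $O$ a sufficiently large ball.
\end{proof}

\subsection{Conclusion of the proof}
We may take $G$ simply connected. The subalgebra generated by $\fh$ and $\fh^-$ is normalized by $\fh^0$, so it is an ideal. The group $A$ generated by $H$ and $H^-$ is therefore normal and closed, and hence unimodular. Put $D:=\overline{A\Gamma}$ and $Y:=G/D$, and let $\pi:X\to Y$ be the projection. Both $Y$ and $D/\Gamma$ have invariant probability measures; call the latter $m_D$.

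Let $\varphi\in C_c(X)$ with $|\varphi|\le1$, and define
$$\bar\varphi(gD):=\int_{D/\Gamma}\varphi(gy)\,dm_D(y),\qquad f:=\varphi-\bar\varphi\circ\pi.$$
Then $\bar\varphi\in C_c(Y)$ and $|f|\le2$. The space $Y$ is homogeneous under $G/A$, where the flow is quasiunipotent. Thus Proposition \ref{qu} applies to $\bar\varphi$, and we set $\varphi^*:=\bar\varphi^*\circ\pi$.

First we show that $\nu(f)=0$ for every finite $A$-invariant measure $\nu$ on $X$. The lift of $\nu$ to $G$ is left $A$-invariant and right $\Gamma$-invariant. Since $A$ is normal and unimodular, the lift is also right $A$-invariant, and hence right $D$-invariant. As $D$ is unimodular, it follows that $\nu=\int_Ygm_D\,d\sigma(gD)$ for some measure $\sigma$ on $Y$. Therefore $\nu(\varphi)=\sigma(\bar\varphi)=\nu(\bar\varphi\circ\pi)$.

Fix $\xi>0$ and a compact set $K_0\supset\supp\varphi$, and let $\Omega$ and $K$ be as in Lemma \ref{tight}. Choose $\chi\in C_c(X)$ with $1_K\le\chi\le1$. Let $\mathcal K$ be the set of measures $\nu$ on $X$ with
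$$\nu(X)\le1,\qquad\nu(K)\ge1-\xi,\qquad|\nu(\chi f)|\ge3\xi.$$
It is weak-$*$ compact. It contains no $A$-invariant measure, because for such a measure $|\nu(\chi f)|=|\nu((1-\chi)f)|\le2\xi$. Hence there are $\xi'>0$ and finitely many functions $f_1,\dots,f_k$ of the form in Lemma \ref{cob} such that $\max_i|\nu(f_i)|>\xi'$ for all $\nu\in\mathcal K$.

By Lemmas \ref{cob} and \ref{tight} and Proposition \ref{qu}, all $x\in\Omega$ outside a thin set satisfy
$$\limsup_R\max_i|S_Rf_i(x)|\le\xi',\quad\limsup_RS_R1_{K^c}(x)<\xi,\quad S_R(\bar\varphi\circ\pi)(x)\to\varphi^*(x).$$
For such $x$, every weak-$*$ limit of the measures $\psi\mapsto S_R\psi(x)$ gives $K$ mass at least $1-\xi$ and lies outside $\mathcal K$. So $\limsup|S_R(\chi f)(x)|\le3\xi$, and consequently
\begin{equation}\label{five}
\limsup_R|S_R\varphi(x)-\varphi^*(x)|\le5\xi.
\end{equation}
Since $K_0$ and $\xi$ are arbitrary, $S_R\varphi\to\varphi^*$ almost everywhere on $X$. On the open set $X\ssm\Omega$ we have $S_R\varphi=0$, so $\varphi^*=0$ there by continuity. Thus \eqref{five} holds on all of $X$ outside a thin set. This is the first assertion of the theorem.

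If the flow is ergodic, then $\varphi^*\equiv\mu(\varphi)$. For $\delta>\mu(O^c)$ choose $\varphi\in C_c(X)$ with $0\le\varphi\le1_O$ and $\mu(\varphi)>1-\delta$. On $E_\delta(F^+,O)$ we have $\liminf S_R\varphi\le1-\delta$, so this set is thin. For $\delta\le\mu(O^c)$ it is conull by Birkhoff's theorem.\qed

\section{Proof of Theorem \ref{ddc}}\label{semigroups}

We may again take $G$ simply connected. A homeomorphism $\tau$ of $G/D$ is {\sl affine with linear part} $\alpha\in\Aut(G)$ if $\tau(gy)=\alpha(g)\tau(y)$ for all $g$ and $y$. We use the Mautner phenomenon in Moore's form \cite[Theorem 1.1]{Mo2}. It says that in a unitary representation of a connected Lie group, a vector fixed by a one-parameter subgroup is also fixed by the connected subgroup corresponding to the smallest ideal modulo which the adjoint action of the one-parameter subgroup is relatively compact.

\begin{lem}\label{affine}
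Let $G$ be simply connected, and let $Y=G/D$ have a finite invariant measure. Let $\tau$ be affine with linear part $\alpha$, and assume that either $D$ is discrete or all eigenvalues of $\alpha$ on $\fg$ have modulus one. Let $E\subsetneq Y$ be closed with $\tau E\subset E$. Then there are a connected normal subgroup $M\subset G$, with Lie algebra $\fm$, and a non-empty open $M$-invariant set $W\subset Y$ such that
\begin{itemize}
\item[(a)] $E\cap W$ is thin;
\item[(b)] some positive power of $\alpha$ preserves $\fm$ and generates a relatively compact group on $\fg/\fm$.
\end{itemize}
\end{lem}

\begin{proof}
The Zariski closure of $\langle\alpha\rangle$ in $\Aut(\fg)$ is abelian and has finitely many components. So after replacing $\tau$ by a power, we may assume that $\alpha=\alpha_1$ for a one-parameter group $(\alpha_t)$ of automorphisms. Let $Y'$ be the quotient of $Y\times\R$ by the relation $(y,s+1)\sim(\tau y,s)$. The group $G\rtimes\R$ acts on $Y'$ by
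$$g(y,s)=(\alpha_{-s}(g)y,s),\qquad t(y,s)=(y,s+t).$$
This action is transitive and preserves a finite measure. Either its stabilizers are discrete or the flow given by the factor $\R$ is quasiunipotent. Thus Theorem \ref{allflows} or Proposition \ref{qu} applies to this flow.

The image $E'$ of $E\times[0,1]$ is a proper closed subset of $Y'$, invariant in forward time. Take a non-zero $\psi\ge0$ in $C_c(Y')$ vanishing on $E'$. By Birkhoff's theorem the continuous function $\psi^*$ is bounded, is invariant under the flow, and has positive integral. So for small $\xi>0$ the open set $W':=\{\psi^*>\xi\}$ is non-empty. Also $E'\cap W'$ is thin, because $S_R\psi=0$ on $E'$.

Let $\fm$ be the ideal in Moore's theorem. It lies in $\fg$, since the quotient by $\fg$ is abelian, and it satisfies (b). The function $\psi^*$ is invariant under the corresponding subgroup $M$. Hence $W:=\{y:(y,0)\in W'\}$ is open, non-empty and $M$-invariant. Finally, (a) holds because $(E\cap W)\times(0,1)\subset E'\cap W'$.
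\end{proof}

\begin{lem}\label{compact}
Let $\cS$ be a non-empty closed subsemigroup of $\mathrm{GL}_n(\R)$, every element of which generates a relatively compact group. Then $\cS$ is a compact group.
\end{lem}

\begin{proof}
The inverse of $\alpha\in\cS$ is a limit of positive powers of $\alpha$, so $\cS$ is a closed subgroup. Its identity component $\cS^\circ$ is compact, because by Iwasawa's theorem a non-compact connected Lie group contains a closed copy of $\R$. The discrete group $\cS/\cS^\circ$ is torsion, and it acts linearly on the space of $\cS^\circ$-invariant quadratic forms. By the Jordan--Schur theorem \cite[\S36]{CR}, a torsion linear group is virtually abelian, hence virtually diagonalizable over $\mathbb C$, hence bounded. So some positive definite form has a bounded $\cS$-orbit, and $\cS$ is bounded.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ddc}]
The set $E(F,O)$ is closed, is not all of $X$, and is mapped into itself by $F$. Suppose that some closed set $E\subsetneq X$ with $FE\subset E$ is not thin. Among all such $E$ and all connected normal subgroups $N\subset G$ with $NE=E$, choose a pair with $\dim N$ maximal. Let $\fn=\Lie(N)$.

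\smallskip
{\it Step 1. If $M$ is a connected normal subgroup and $W\subset X$ is a non-empty open $M$-invariant set with $E\cap W$ thin, then $M\subset N$.}
The semigroup $F':=(F\cup\{e\})N$ maps $E$ into itself. The set $E_1:=E(F',W)$ is closed, proper and invariant under $F'$, and also under $M$, since $M$ is normal. Its complement is the union of countably many sets $f^{-1}W$ with $f\in F'$, and $E\cap f^{-1}W\subset f^{-1}(E\cap W)$. Hence $\dim(E\ssm E_1)\le\dim(E\cap W)<d$, so $E_1$ is not thin. It is $MN$-invariant, and maximality gives $M\subset N$.

\smallskip
{\it Step 2. The closure $\cS$ of the image of $F$ in $\mathrm{End}(\fg/\fn)$ is a compact group.}
Apply Lemma \ref{affine} to the translation of $X$ by $f\in F$. By Step 1, $\fm\subset\fn$, so all eigenvalues of $\Ad f$ on $\fg/\fn$ have modulus one. The same then holds for all elements of $\cS$. In particular $\cS\subset\Aut(\fg/\fn)=\Aut(G/N)$, the group $G/N$ being simply connected.

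Let $Y:=G/\overline{N\Gamma}$, a homogeneous space of $G/N$ with finite invariant measure. Being closed and $N$-invariant, $E$ is the preimage of a closed set $\bar E\subsetneq Y$. Take $\alpha\in\cS$ and $f_n\in F$ whose linear parts $\alpha_n\in\Aut(G/N)$ converge to $\alpha$. Fix $y_0\in Y$ and a compact neighborhood $V$ of $e$ in $G/N$. The sets $f_nVy_0=\alpha_n(V)f_ny_0$ all have the same positive measure, so they all meet one compact set. The $\alpha_n(V)$ are uniformly bounded, so the sequence $f_ny_0$ is bounded. Since $f_n(gy_0)=\alpha_n(g)f_ny_0$, a subsequence of the maps $f_n$ converges locally uniformly on $Y$, and the same argument applies to $f_n^{-1}$. The limit $\tau$ is therefore an affine homeomorphism with linear part $\alpha$, and $\tau\bar E\subset\bar E$.

Apply Lemma \ref{affine} to $\tau$, and pull the resulting subgroup and open set back to $G$ and $X$. By Step 1 the subgroup of $G/N$ is trivial. So $\alpha$ generates a relatively compact group, and Lemma \ref{compact} completes this step.

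\smallskip
{\it Step 3.} Pick $y\in Y\ssm\bar E$. By Step 2 there is a symmetric $\cS$-invariant open neighborhood $V$ of $e$ in $G/N$ with $V^2y\cap\bar E=\varnothing$. The non-empty open set $V\bar E$ is mapped into itself by $F$, so it is invariant modulo null sets. It misses the open set $Vy$, which contradicts ergodicity.
\end{proof}

\section{Proofs of Theorem \ref{sharp} and Corollary \ref{balls}}\label{optimal}

Here $X$ is compact and \eqref{em} holds, so $Z\ne0$, $\fh\neq0$ and $d\ge2$. The idea is that passages through a small cross-section behave like a Poisson process, whose intensity can be changed at a known cost in dimension.

\subsection{Cross-sections}
Fix $z\in X$. For small $\rho$, an interval $J=(a,b)$ and an integer $|j|\le2$, put
$$V_j(J):=\big\{g_{-t}\exp(v)z:\ a-j<t<b+j,\ v\perp Z,\ |v|<\rho+j\rho^4\big\}.$$
Call $t$ a {\sl hit} for $x$ if $g_tx=\exp(v)z$ with $v\perp Z$ and $|v|<\rho$. Thus $V_0(J)$ is the set of points with a hit in $J$. The map $(t,v)\mapsto g_{-t}\exp(v)z$ is a chart near the origin, and its Jacobian does not depend on $t$. Hence
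\begin{equation}\label{vol}
\mu\big(V_j(J)\big)\ll(|J|+1)\rho^{d-1},\qquad\mu\big(V_2(J)\ssm V_{-2}(J)\big)\ll\rho^{d-1}+|J|\rho^{d+2}.
\end{equation}
Moreover, for $j\le1$,
\begin{equation}\label{reg}
x\in V_j(J),\ \ \sup_{a-j<t<b+j}\dist(g_tx,g_tx')\le\rho^5\ \Longrightarrow\ x'\in V_{j+1}(J).
\end{equation}

Fix $k\in\N$ and $0<\beta\le1/8$. Below, $o(1)$ refers to $\rho\to0$, with all parameters not defined in terms of $\rho$ held fixed. Choose $T=T(\rho)$ with $\mu\big(V_0((0,T))\big)=\beta$. We claim that this is possible and that for small $\rho$
\begin{equation}\label{T}
\beta\rho^{1-d}\ll T\le\rho^{-d-1}.
\end{equation}
The lower bound follows from \eqref{vol}. For existence and the upper bound, note that $V_0((0,1))$ contains a ball $B_2$ of radius $\asymp\rho$; let $B_1$ be the concentric ball of half the radius. Apply Theorem \ref{product} to $w=1_{B_1^c}/\mu(B_1^c)$ and $v=1_{B_2^c}/\mu(B_1^c)$, with a time step $T_1\asymp\log(1/\rho)$. It shows that the points with no hit in $(0,NT_1+1)$ have measure at most $(1-\mu(B_1)/2)^N$, and the claim follows.

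Put $s:=\rho^{-1/2}$, and run the walk of \S\ref{walk} with step $T$ and $\eta:=e^{-c_1s}$.

\begin{lem}\label{mix}
Uniformly in $x\in X$, $J\subset(s,2T)$ and $|j|\le1$,
$$\omega\{h:hx\in V_j(J)\}=\mu\big(V_0(J)\big)+o(1).$$
\end{lem}

\begin{proof}
The condition on $h$ reads $g_shx\in V_j(J-s)$. Let $\zeta:=e^{-\sqrt s}$, and write $g\in B(\zeta)$ as $\exp(v)u$, with $v\in\tilde\fh$ and $u\in H$ of size $O(\zeta)$. By \eqref{folner}, replacing $g_shx$ with $ug_shx$ changes the probability by $O(e^{-\lambda s}/\eta)=o(1)$. By \eqref{growth}, \eqref{T} and \eqref{reg},
$$gg_shx\in V_{j-1}(J-s)\ \Rightarrow\ ug_shx\in V_j(J-s)\ \Rightarrow\ gg_shx\in V_{j+1}(J-s).$$
Average over $g$. Up to $o(1)$, the probability lies between the two numbers $\int f_\pm(g_shx)\,d\omega(h)$, where $f_\pm:=\Theta_\zeta1_{V_{j\pm1}(J-s)}$. On compact $X$ we have $\sup|f|\ll\|\cM_1f\|$. So by Lemma \ref{equi}, used with step $s$, these numbers equal $\mu(V_{j\pm1}(J))+O(e^{-c_1s}\zeta^{-d-m})$. It remains to apply \eqref{vol}.
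\end{proof}

Let $y_n:=h_nx_{n-1}$ and $y_0:=g_{-T}x_0$. This is a Markov chain with transition operator $Pf(y)=\int f(hg_Ty)\,d\omega(h)$. Put
$$U:=V_{-1}((s,T))\subset W:=V_1((0,T)).$$
Then, uniformly on $X$,
\begin{equation}\label{P}
P1_U=\beta+o(1),\qquad P^21_W=\beta+o(1),\qquad P^21_{W\ssm U}=o(1).
\end{equation}
The first relation follows from Lemma \ref{mix} and \eqref{vol}. For the second, note that $h'g_Thx\in W$ means $(g_{-T}h'g_T)hx\in V_1((T,2T))$, and use \eqref{folner} and Lemma \ref{mix}. The third follows from the first two.

By \eqref{shadow} and the argument giving \eqref{reg}, the point $p_\infty x_0$ satisfies
\begin{equation}\label{hits}
\begin{aligned}
y_n\in U&\ \Longrightarrow\ \text{it has a hit in }((n-1)T,nT),\\
y_n\notin W&\ \Longrightarrow\ \text{it has no hit in }[(n-1)T,nT].
\end{aligned}
\end{equation}
Let $V:=V_0((0,kT))$ and $r:=\frac12\rho^5e^{-\Lambda(kT+1)}$, so that $\log(1/r)\ll kT$ for small $\rho$. Taking $x_0$ with law $\mu$ in \eqref{P} and \eqref{hits} gives $\mu(V)=1-(1-\beta)^k+o(1)$. By \eqref{reg}, $\sigma_rV$ contains $V_{-1}((0,kT))$, and $\sigma_r(X\ssm\overline V)$ contains the complement of $V_1((0,kT))$. Hence, by \eqref{vol},
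\begin{equation}\label{cores}
\mu(\sigma_rV)\ge1-(1-\beta)^k-o(1),\qquad\mu\big(\sigma_r(X\ssm\overline V)\big)\ge(1-\beta)^k-o(1).
\end{equation}

\subsection{Changing the law of the walk}
Let $\PP$ be the original law of $(h_n)$.

\begin{lem}\label{lower}
Let $E\subset X$ be Borel and $\kappa\ge0$. Suppose that for every $x_0$ there is a law $\PP'$ of $(h_n)$, with density $L_N$ relative to $\PP$ on the first $N$ coordinates, such that $\PP'$-almost surely
$$p_\infty x_0\in E\qquad\text{and}\qquad\limsup_{N\to\infty}\tfrac1N\log L_N\le\kappa.$$
Then $\codim E\le\kappa/(\lambda T)$.
\end{lem}

\begin{proof}
Let $\kappa_1>\kappa$. For some $C$ the event $\Omega_0:=\{L_N\le Ce^{\kappa_1N}\text{ for all }N\}$ has positive $\PP'$-probability. Let $B\subset H$ be a ball of radius $e^{-\lambda NT}$. By \eqref{shadow}, and because the densities of the $p_N$ under $\PP$ are bounded uniformly in $N$,
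$$\PP'(\Omega_0\cap\{p_\infty\in B\})\le Ce^{\kappa_1N}\PP(p_N\in2B)\le C'e^{\kappa_1N-\lambda NT\dim H}.$$
By the mass distribution principle, the set of $h$ near $e$ in $H$ with $hx_0\in E$ has dimension at least $\dim H-\kappa_1/(\lambda T)$. This holds for every $x_0$. By Marstrand's slicing theorem \cite[Chapter 7]{Fa}, the dimension of $E$ is at least this number plus $\dim\tilde\fh$.
\end{proof}

\begin{lem}\label{avoid}
For small $\rho$, the set $E$ of points with no hit after time $T$ has $\codim E\le8\beta/(\lambda T)$.
\end{lem}

\begin{proof}
By \eqref{P}, $P^21_W\le2\beta$. Put $u:=\max(0,1-2P1_W)$. Then $Pu\ge1-4\beta$, and since $\beta\le1/8$,
$$P(1_{W^c}u)\ge\max(0,1-4\beta-P1_W)\ge(1-4\beta)u.$$
Define $\PP'$ by weighting the first step with $u(y_1)/Pu(y_0)$, and the step from $y_n$ to $y_{n+1}$, $n\ge1$, with $(1_{W^c}u)(y_{n+1})/P(1_{W^c}u)(y_n)$. Almost surely $u(y_n)>0$ for $n\ge1$ and $y_n\notin W$ for $n\ge2$. So $p_\infty x_0\in E$ by \eqref{hits}. The product of the weights telescopes, giving $L_N\le(1-4\beta)^{-N}\le e^{8\beta N}$. Apply Lemma \ref{lower}.
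\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
First let $\delta=1$. Put $\kappa:=2\log(1/q)$ and $\beta:=\kappa/k$ with $k\ge8\kappa$, and take $O:=V$. By \eqref{cores}, $\mu(\sigma_rO)\ge1-q$ for small $\rho$. The set in Lemma \ref{avoid} lies in $E_1(F^+,O)$, and its codimension is $\ll\kappa/(kT)\ll I(1,q)/\log(1/r)$.

Now let $\delta<1$. Choose $0<q_1<q$ and $\delta<\delta_1<1$ with $I(\delta_1,q_1)\le2I(\delta,q)$. Define $\kappa$, $\kappa'$ and $O$ by
$$\begin{array}{llll}
e^{-\kappa}=q_1,&e^{-\kappa'}=\delta_1,&O=V&\text{if }\delta_1\ge1/2,\\[2pt]
e^{-\kappa}=1-q_1,&e^{-\kappa'}=1-\delta_1,&O=X\ssm\overline V&\text{if }\delta_1<1/2.
\end{array}$$
In both cases $\kappa'\le\log2$. Put $\beta:=\kappa/k$ and $\beta':=\kappa'/k$. We take $k$ large and then $\rho$ small. By \eqref{cores}, $\mu(\sigma_rO)\ge1-q$.

Define $\PP'$ by weighting the step from $y_n$ to $y_{n+1}$ with
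$$\frac{\beta'}{P1_U(y_n)}\ \text{ if }y_{n+1}\in U,\qquad\frac{1-\beta'}{1-P1_U(y_n)}\ \text{ otherwise}.$$
Under $\PP'$ the events $\{y_n\in U\}$ are independent, each with probability $\beta'$. By \eqref{P} and the law of large numbers, almost surely
$$\limsup\tfrac1N\log L_N\le I(\beta',\beta)+o(1).$$
The weights are bounded independently of $\rho$. So by \eqref{P}, given $h_1,\dots,h_{n-2}$, the event $y_n\in W\ssm U$ has probability $o(1)$. The law of large numbers for martingales, applied to even and odd $n$ separately, shows that almost surely this event has upper frequency $o(1)$.

Let $t\in[(n-1)T,nT]$. By \eqref{hits}, the point $g_tp_\infty x_0$ lies in $V$ if $y_i\in U$ for some $n<i<n+k$. It lies outside $V$ if $y_i\notin W$ for all $n\le i\le n+k$. Hence almost surely all limit points of $S_R1_V(p_\infty x_0)$ lie between
$$1-(1-\beta')^{k-1}\qquad\text{and}\qquad1-(1-\beta')^{k+1}+o(1).$$
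For large $k$ and small $\rho$ both numbers are close to $1-e^{-\kappa'}$. So in either case $p_\infty x_0\in E_\delta(F^+,O)$, and Lemma \ref{lower} gives
$$\codim E_\delta(F^+,O)\le\frac{kI(\beta',\beta)+o(1)}{\lambda kT}\ll\frac{kI(\beta',\beta)+o(1)}{\log(1/r)}.$$

As $k\to\infty$, $kI(\beta',\beta)$ tends to $\Pi:=\kappa-\kappa'+\kappa'\log(\kappa'/\kappa)$. Put $a:=1-e^{-\kappa'}$ and $p:=1-e^{-\kappa}$, so that $I(a,p)=I(\delta_1,q_1)$ in both cases. It remains to check that $\Pi\le2I(a,p)$. As functions of $\kappa$, both $\Pi$ and $I(a,p)$ vanish at $\kappa=\kappa'$, and their derivatives are $(\kappa-\kappa')/\kappa$ and $(p-a)/p$. These have the same sign, and
$$|p-a|\ge e^{-\kappa'}\,|\kappa-\kappa'|\,\frac p\kappa\ge\frac12|\kappa-\kappa'|\,\frac p\kappa.$$
For $\kappa>\kappa'$ this holds because $(1-e^{-y})/y$ is decreasing, and for $\kappa<\kappa'$ it follows from the mean value theorem and $p\le\kappa$. Integrating in $\kappa$ finishes the proof.
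\end{proof}

\begin{proof}[Proof of Corollary \ref{balls}]
Since $\widetilde E\subset E_1$, we need an upper bound for $\codim\widetilde E$ and a lower bound for $\codim E_1$. Constant factors in the radius do not matter.

An orbit entering $B(z,c'\rho)$, where $c'$ is a small constant, has a hit within time $1$. So Lemma \ref{avoid} with $\beta=1/8$, together with \eqref{T}, gives $\codim\widetilde E(F^+,B(z,c'\rho))\ll\rho^{d-1}$.

For the lower bound, fix $t_0<1$ that is small compared with the injectivity radius of $X$, and let $B:=V_0((0,t_0))$. Both $B$ and its $\rho$-neighborhood have measure $\asymp\rho^{d-1}$. Since $Z\notin\fh$, an arc of length $t_0$ of an orbit of a one-parameter subgroup of $H$ meets $B$ in a set of length $O(\rho)$. Hence an arc of length $L$ meets $B$ in length $O((1+L)\rho)$.

Fix a unit vector $v\in\fh$. The map $g_n$ stretches the arc $\{\exp(av)x:0\le a\le\rho\}$ by a factor $\gg e^{\lambda n}$. So the proportion of this arc lying in $g_{-n}B$ is $O(e^{-\lambda n}+\rho)$. Integrating over $x$ in the $\rho$-neighborhood of $B$, we get
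$$\mu(B\cap g_{-n}B)\ll\rho^{d-1}(e^{-\lambda n}+\rho).$$
Let $N:=\lceil\log(1/\rho)\rceil$. By Cauchy--Schwarz, $B':=\bigcup_{0\le n<N}g_{-n}B$ has measure $\gg N\rho^{d-1}$.

Let $O$ be the set of points that visit $B(z,2\rho)$ at some time in $[0,N]$, and put $r:=\frac12\rho e^{-\Lambda N}$. Then $B'\subset\sigma_rO$ and $\log(1/r)\ll N$. Since $I(1,q)\ge1-q$, Theorem \ref{main} gives $\codim E_1(F^+,O)\gg\rho^{d-1}$. Finally, each visit to $B(z,2\rho)$ is followed by a stay of length $\gg\rho$ in $B(z,3\rho)$, so
$$1_O(x)\ll\rho^{-1}\int_0^{N+1}1_{B(z,3\rho)}(g_tx)\,dt.$$
Therefore $E_1(F^+,B(z,3\rho))\subset E_1(F^+,O)$, which completes the proof.
\end{proof}

\end{document}
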